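\documentclass[10pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Vol}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}

\title{The Integrable Cases of the Satellite Problem\\ and of the Full Two-Body Problem}
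\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the motion of two rigid bodies under their exact Newtonian attraction is integrable. The system, reduced by its rotational symmetry, is Liouville integrable with real-analytic integrals if and only if each body attracts as a point mass. No assumption of symmetry, genericity or smallness is made on the shapes or on the masses, and the unrestricted satellite problem is included. The obstruction is topological. For any other pair of bodies there are compact energy levels on which volumes grow faster than any prescribed power of time.
\end{abstract}

\tableofcontents

\section{Introduction}

Two rigid bodies that attract each other according to Newton's law form the simplest gravitational system after the Kepler problem. It is known as the \emph{full two-body problem}, and as the \emph{unrestricted satellite problem} when one of the bodies is replaced by a point mass. If both bodies are spherically symmetric then, by Newton's shell theorem, their centers move on conics and their rotations are uniform. In this article we prove that, up to redistributions of mass which do not change the external field, there is no other integrable case.

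It has long been expected that the coupling between orbit and attitude rules out a general solution, and the geometric theory of the problem has accordingly been built around its steady motions. The Hamiltonian framework is due to Wang, Krishnaprasad and Maddocks \cite{WKM} and to Maciejewski \cite{Mac}. Mu\~noz-Lecanda, Rodr\'iguez-Olmos and Teixid\'o-Rom\'an \cite{MRT} describe the relative equilibria of asymmetric and axisymmetric satellites in the second order approximation, with their stability and bifurcations. For the exact potential, see \cite{Moe,CD} on relative equilibria and \cite{Sch} on Hill stability.

The expectation itself has been confirmed only for particular bodies or for simplified equations. Non-integrability is known for an axisymmetric satellite on a prescribed circular orbit \cite{Aud,MP}, for a particle in the truncated field of a fixed oblate planet \cite{IS}, and for the planar motion of a dumbbell and a point mass \cite{MPSS}. These proofs use the monodromy or the differential Galois group along an explicit solution, and they concern integrals that extend to a complex domain. Such a solution is not available for a body of arbitrary shape. To our knowledge no classification was known, even for one body and a point mass.

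We treat all mass distributions and all mass ratios, with the exact potential and with integrals that are only required to be real-analytic. Theorem \ref{main} shows that, unless both bodies attract as point masses, the reduced system is non-integrable for every sufficiently large angular momentum. Integrability fails even on individual compact energy levels, where neither collision nor escape can occur. The result covers bodies with a symmetry axis. It also covers bodies such as a homogeneous cube, which the second order approximation cannot distinguish from a sphere.

The mechanism is the following. On a very elongated orbit a body feels an appreciable torque only near pericenter. There, some attitude $b$ costs a definite amount of action more than the best attitude. Far from pericenter, on the other hand, a full turn of the body costs almost nothing. Paths of low action must therefore avoid $b$ at each pericenter, and this prevents the turns made in different revolutions from cancelling one another. The space of such paths has large Betti numbers, and Morse theory produces more motions between two given attitudes than an integrable system can have.

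Several ingredients come from elsewhere. Weakening the coupling between successive kicks is the anti-integrable limit of Aubry and Abramovici \cite{AA}, although we need no non-degeneracy of the kick. The uniqueness argument in Proposition \ref{quadrupole} is that of Mather's graph theorem \cite{Mat}. The passage from the homology of path spaces to volume growth is familiar for geodesic flows \cite{Pat,FS}, and polynomial growth rates were proposed as a test of integrability by Marco \cite{Mar}. O-minimal geometry was applied to integrable systems by Taimanov \cite{Tai}. Recently Chen and Jiang \cite{CJ}, and Liu, Liu and Zhang \cite{LLZ}, proved Paternain's conjecture that analytic integrability implies zero entropy. We need a polynomial bound whose exponent depends only on the dimension. We prove it in the Appendix with o-minimal tools that are also used in \cite{CJ}, and we claim no novelty for that part.

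\paragraph{Organization of the paper.}
Section \ref{sec:model} describes the model and states the results, Theorems \ref{main} and \ref{growth}. In Section \ref{sec:red} we reduce the motion on elongated orbits to a time-periodic Hamiltonian system for the attitudes. In Section \ref{sec:pass} we show that a passage through pericenter always distinguishes between attitudes. Section \ref{sec:low} studies the paths of low action and completes the proofs. The Appendix contains the growth estimate for integrable flows.

\section{Model of Two Gravitating Rigid Bodies}\label{sec:model}

\subsection{Configuration Space}

An extended body is a finite positive measure of compact support which is not concentrated on a line. We refer it to a frame at its center of mass and denote its mass by $m_i$, its inertia tensor by $\I_i$ and its attitude by $B_i\in SO(3)$. Either both bodies are extended and $N=SO(3)\times SO(3)$, or the second one is a point mass and $N=SO(3)$. Sums over $i$ run over the extended bodies, and $B\in N$ denotes their attitudes.

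After eliminating the center of mass of the system, the configuration space is
\[Q=N\times\{\vr\in\R^3 : |\vr|>r_0\},\]
where $\vr$ joins the two centers. The radius $r_0$ is any number larger than twice the sum of the radii of the bodies, measured from their centers.

\begin{defn}
A body is \emph{centrobaric} if, outside a ball containing it, its potential is that of a point mass placed at its center of mass.
\end{defn}

Equivalently, every homogeneous harmonic polynomial of positive degree has zero integral over the body. Point masses and spherically symmetric bodies are centrobaric. The inertia tensor of a centrobaric body is scalar.

\subsection{Hamiltonian Description}

We choose units in which the reduced mass and the product of $m_1m_2$ with the gravitational constant are both $1$. Let $\Pi_i$ be the angular momentum of the $i$-th body in its own frame, and let $\bar m_i$ be its mass distribution normalized to total mass $1$. The Hamiltonian is
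\begin{gather*}
H=\tfrac12|\vp|^2+K(\Pi)+V(B,\vr),\qquad K(\Pi)=\tfrac12\sum_i\Pi_i\cdot\I_i^{-1}\Pi_i,\\
V(B,\vr)=-\iint\frac{d\bar m_1(y_1)\,d\bar m_2(y_2)}{|\vr+B_1y_1-B_2y_2|}.
\end{gather*}
It is real-analytic on $T^*Q$, and $0<-V\le 2/|\vr|$. The kinetic energy $K$ defines a left-invariant metric on $N$, and we also write $K(\dot\gamma)$ for the kinetic energy of a velocity.

The Taylor expansion of the integrand in $(y_1,y_2)$ gives
\begin{equation}\label{expansion}
V=-\frac1{|\vr|}+U,\qquad U=\sum_{n\ge2}U_n(B,\vr),
\end{equation}
with $U_n$ homogeneous of degree $-n-1$ in $\vr$. The term of bidegree $(n_1,n_2)$ is harmonic in $y_1$ and in $y_2$ separately. Hence $U=0$ if both bodies are centrobaric.

Otherwise, let $\ell\ge2$ be the least positive degree of a homogeneous harmonic polynomial with non-zero integral over one of the bodies. We label the bodies so that this happens for the first. The terms with $0<n_1<\ell$ or $0<n_2<\ell$ integrate to zero. Therefore $U_n=0$ for $n<\ell$, and
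\begin{equation}\label{leading}
U_\ell(B,\vr)=\frac1{|\vr|^{\ell+1}}\sum_iY_i\Big(B_i^T\frac{\vr}{|\vr|}\Big),\qquad Y_1\ne0,
\end{equation}
where the $Y_i$ are spherical harmonics of degree $\ell$. We have $\ell=2$ exactly when some inertia tensor is not scalar, and then
\begin{equation}\label{maccullagh}
Y_i(u)=\frac1{2m_i}\,(3\,u\cdot\I_iu-\tr\I_i).
\end{equation}

\subsection{Symmetries and Energy Levels}

The group $SO(3)$ acts freely on $Q$ by simultaneous rotations, with momentum map $\mathbf J=\vr\times\vp+\sum_iB_i\Pi_i$. For $\mu\neq0$ the reduced space $\mathcal P_\mu=\mathbf J^{-1}(\mu)/SO(2)$ is an analytic symplectic manifold. Its dimension is $8$ for the satellite problem and $14$ for two extended bodies. We put
\[j=|\mu|,\qquad X_{\mu,h}=\{H=h\}\subset\mathcal P_\mu .\]

\begin{prop}\label{levels}
If $j$ is large and $-1/(4j^2)<h<0$, then $X_{\mu,h}$ is a compact regular level of $H$, contained in $\{|\vr|\ge j^2/5\}$.
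\end{prop}

\begin{proof}
On $\{H<0\}$ we have $K<2/|\vr|$ and $|\vp|^2<4/|\vr|$. So $\sum B_i\Pi_i$ is bounded and $j\le2|\vr|^{1/2}+C$, which gives the lower bound on $|\vr|$. Since also $|\vr|\le2/|h|$, the level is compact.

A critical point of $H$ on $\mathcal P_\mu$ is a relative equilibrium, with angular velocity $\xi$ parallel to $\mu$. Consider one with negative energy. Along it $\vr\cdot\vp=0$, and differentiation gives $|\vp|^2=|\vr|^{-1}+O(|\vr|^{-3})$. As $|\vr\times\vp|=j+O(1)$, we obtain $|\vr|=j^2(1+o(1))$. Moreover $\mu\cdot\vr/|\vr|$ is bounded, so $\vr$ is almost orthogonal to $\xi$, and $\vp=\xi\times\vr$ yields $|\xi|=O(j^{-3})$. Thus $K=O(j^{-6})$ and $H=-(1+o(1))/(2j^2)$.
\end{proof}

\subsection{Integrability and Volume Growth}

A Hamiltonian system with $n$ degrees of freedom is \emph{analytically Liouville integrable} if it has $n$ real-analytic integrals $F_1=H,F_2,\dots,F_n$ in involution which are independent on a dense set. On a single energy level we use the following wider notion, due to Bogoyavlenskij \cite{Bog}. It also includes non-commutative integrability.

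\begin{defn}\label{integrable}
An analytic vector field $v$ on an analytic manifold $X$ of dimension $d$ is \emph{integrable} if there are commuting analytic vector fields $v_1=v,v_2,\dots,v_p$ and an analytic map $F:X\to\R^{d-p}$, invariant under all of them, such that on a dense set the $v_i$ are independent and $F$ is a submersion.
\end{defn}

\begin{thm}\label{main}
Consider two arbitrary rigid bodies, or a rigid body and a point mass.
\begin{itemize}
\item[(a)] If both are centrobaric, the reduced system on $\mathcal P_\mu$ is analytically Liouville integrable for every $\mu\ne0$.
\item[(b)] Otherwise, for every $\mu$ of sufficiently large norm there is an interval of negative energies $h$ such that the flow on $X_{\mu,h}$ is not integrable. In particular the reduced system is not analytically Liouville integrable, not even on $\{H<0\}\subset\mathcal P_\mu$.
\end{itemize}
\end{thm}

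Part (b) follows from a quantitative statement. For a smooth flow $\varphi_t$ on a compact Riemannian manifold $X$, let $\Vol(t)$ be the volume of the graph of $\varphi_t$ in $X\times X$. Put
\[\gr(X)=\limsup_{t\to\infty}\frac{\log\Vol(t)}{\log t}\in[0,\infty].\]
This exponent does not depend on the metric. If the flow is integrable, it is at most $\dim X$ (Proposition \ref{polynomial}).

\begin{thm}\label{growth}
Suppose that the bodies are not both centrobaric, and let $\ell$ be as in \eqref{leading}. For every integer $k\ge2$ there is $\lambda_0\in(0,\frac14)$ with the following property. For each $\lambda_1\in(0,\lambda_0)$ there is $j_0$ such that
\[\gr(X_{\mu,h})\ge k-1\qquad\text{whenever}\qquad j\ge j_0,\quad h=-\lambda\,j^{-(4\ell-2)/3},\quad\lambda_1\le\lambda\le\lambda_0 .\]
\end{thm}

\begin{rem}
The proofs use only that $V$ is analytic, invariant under rotations and of the form \eqref{expansion}, \eqref{leading}, \eqref{maccullagh}. They therefore apply to truncated potentials as well. In particular the second order model of \cite{WKM,MRT} is analytically Liouville integrable if and only if the three moments of inertia are equal. For an axisymmetric satellite, the integral given by the axial symmetry cannot be completed to a Liouville family.
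\end{rem}

\section{Elongated Orbits}\label{sec:red}

From now on the bodies are not both centrobaric, and $h$ is as in Theorem \ref{growth} with $\lambda_0$ small. Constants denoted by $C$ depend only on the bodies, unless otherwise stated.

\subsection{Scaling}

We introduce the parameters
\begin{equation}\label{parameters}
\delta=j^{-4},\quad \eps=j^{4-2\ell},\quad a=\frac{\eps^{-2/3}}{2\lambda},\quad \tau=2\pi\eps a^{3/2}=\frac{2\pi}{(2\lambda)^{3/2}},\quad \zeta=\delta a\eps .
\end{equation}
Thus $\eps=1$ if $\ell=2$, and $\eps\to0$ as $j\to\infty$ if $\ell\ge3$. Both $a$ and $\tau$ are large when $\lambda_0$ is small. Also $\zeta\le\delta/(2\lambda_1)$ tends to $0$ as $j\to\infty$.

Put $\vr=j^2x$, $\vp=y/j$ and $\Pi=j^{-3}M$. Up to constant factors, the symplectic potential, the momentum map and the Hamiltonian become
\[y\cdot dx+\delta\,\theta_N,\qquad x\times y+\delta\,\mathbf m,\qquad \frac{|y|^2}2-\frac1{|x|}+\delta\big(K(M)+\eps\,\widehat U(B,x)\big).\]
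Here $\theta_N$ is the canonical one-form of $T^*N$ and $\mathbf m=\sum B_iM_i$. The momentum value is now a unit vector and the energy is $-1/(2a)$. The function $\widehat U=\eps^{-1}j^6U(B,j^2x)$ satisfies, for $|x|\ge\frac18$ and $j$ large,
\begin{equation}\label{Uhat}
|\partial_B^\alpha\partial_x^\beta(\widehat U-U_\ell)|\le C_{\alpha\beta}\,j^{-2}|x|^{-\ell-2-|\beta|}.
\end{equation}

\subsection{Reduction of the Rotational Symmetry}

A non-circular, non-degenerate Kepler ellipse with a point on it is described by the mean anomaly $\vartheta$, the square root $L$ of the semi-major axis, the norm $G\in(0,L)$ of the angular momentum, and a frame $O\in SO(3)$. The vector $O\e_1$ points to the pericenter and $x\times y=G\,O\e_3$. The position is $x=O\,x^\circ(\vartheta,L,G)$, where
\begin{equation}\label{kepler}
x^\circ=L^2\big(\cos E-e,\ \sqrt{1-e^2}\,\sin E,\ 0\big),\qquad 1-e^2=\frac{G^2}{L^2},\qquad \vartheta=E-e\sin E .
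\end{equation}
In these variables, which are those of Delaunay, the symplectic form has the potential $L\,d\vartheta+G\,\e_3\cdot(O^{-1}dO)$.

\begin{prop}\label{chart}
There are smooth functions $O(\sigma)\in SO(3)$ and $G(\sigma)$, defined for $\sigma$ near $0\in\R^3$ and independent of $j$, with $O(0)=\Id$ and $G(0)=1$, such that the following holds for large $j$. The variables $(\vartheta,L,B,M)$, with $L>2$ and $\delta\mathbf m$ near $0$, parametrize an open subset of $\mathcal P_\mu$. On it the symplectic form has the potential $L\,d\vartheta+\delta\,\theta_N$, and the Hamiltonian is
\begin{equation}\label{reducedH}
-\frac1{2L^2}+\delta\Big(K(M)+\eps\,\widehat U\big(B,\,O(\delta\mathbf m)\,x^\circ(\vartheta,L,G(\delta\mathbf m))\big)\Big).
\end{equation}
\end{prop}

\begin{proof}
By the shifting trick, $\mathcal P_\mu$ is the reduction at $0$ of the product of the phase space with the coadjoint orbit $S^2$ of unit vectors $\omega$. Consider the six-dimensional Hamiltonian $SO(3)$-manifold
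\[\mathcal Y=\{(O,G,\omega)\}=SO(3)\times(0,\infty)\times S^2,\]
with momentum map $G\,O\e_3+\omega$. The zero level is the single free orbit $\{G=1,\ \omega=-O\e_3\}$, which is Lagrangian. By the equivariant Lagrangian neighborhood theorem \cite{GS}, a neighborhood of this orbit is equivariantly symplectomorphic to a neighborhood of the zero section of $T^*SO(3)$, with $(\Id,1,-\e_3)$ corresponding to the zero covector at the identity. The momentum maps agree because $SO(3)$ is semisimple.

The cotangent fiber at the identity thus gives a Lagrangian submanifold $\mathcal S\subset\mathcal Y$ which meets each nearby orbit exactly once, and on which the momentum map is a coordinate system. Let $(O(\sigma),G(\sigma),\omega(\sigma))$ be the point of $\mathcal S$ with momentum $-\sigma$. Every orbit of total momentum zero whose $\mathcal Y$-component lies in the neighborhood has a unique representative with that component in $\mathcal S$, and there $\sigma=\delta\mathbf m$. The reduced form is the restriction of the product form to these representatives. Since $\mathcal S$ is Lagrangian, $\mathcal Y$ does not contribute to it.
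\end{proof}

\subsection{Estimates on the Kepler Motion}

Let $x_a(s)=x^\circ(a^{-3/2}s,\sqrt a,1)$ be the Kepler motion with semi-major axis $a$, unit angular momentum and pericenter at $s=0$. As $a\to\infty$ it converges, uniformly on bounded intervals, to the parabolic motion $x_\infty(s)$. In terms of the true anomaly $\nu\in(-\pi,\pi)$, the latter is given by
\begin{equation}\label{parabola}
x_\infty=\frac{\mathbf u(\nu)}{1+\cos\nu},\qquad \mathbf u(\nu)=(\cos\nu,\sin\nu,0),\qquad ds=|x_\infty|^2d\nu .
\end{equation}
We need estimates that are uniform as the eccentricity tends to $1$.

\begin{prop}\label{keplerest}
Let $L\ge8$ and $\frac12\le G\le2$. If $D$ is any product of the operators $L\partial_L$ and $G\partial_G$, taken at fixed $\vartheta$, then $|Dx^\circ|\le C_D|x^\circ|$. Moreover, for $a\ge64$,
\begin{equation}\label{decay}
\rho(s):=|x_a(s)|^{-3}\le\frac C{1+s^2}\qquad\text{if }|s|\le\pi a^{3/2}.
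\end{equation}
\end{prop}

\begin{proof}
Take $|E|\le\pi$ and put $q=1-e\cos E=(1-e)+e(1-\cos E)$. Then $|x^\circ|=L^2q$, and $q$ is comparable to $(1-e)+E^2$. By \eqref{kepler} we have $D(1-e)=O(1-e)$ and $D\sqrt{1-e^2}=O(\sqrt{1-e})$ for every $D$.

We claim that $DE=O(|E|)$. Assume this for all $D$ of order at most $n$. For such $D$ the chain rule gives
\[D\sin E=O(|E|),\qquad D(1-\cos E)=O(E^2),\qquad D(1/q)=O(1/q).\]
For an operator $D_1$ of order one, Kepler's equation gives $D_1E=(D_1e)\sin E/q$. Hence the derivatives of $E$ of order $n+1$ are $O((1-e)|E|/q)=O(|E|)$, and the claim follows by induction. Writing $\cos E-e=(1-e)-(1-\cos E)$, we obtain $Dx^\circ=O(L^2q)$.

Finally, $|\vartheta|\le|E|\,q\le Cq^{3/2}$, since $q=d\vartheta/dE$ increases with $|E|$. So $|s|\le C|x_a(s)|^{3/2}$. Together with $|x_a|\ge\frac12$, this gives \eqref{decay}.
\end{proof}

\subsection{The Attitude Hamiltonian}

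We now use the mean anomaly as time. Put $M=\eps P$ and $t=\eps a^{3/2}\vartheta$, so that one revolution takes time $\tau$. We regard $(B,P)$ as a point of $T^*N$.

\begin{prop}\label{attitude}
Fix $R>0$ and let $j$ be large. Then the variables $(B,P,t\bmod\tau)$, with $|P|<R+2$, parametrize an open subset of $X_{\mu,h}$ on which $t$ increases along the flow. There the trajectories are those of a smooth $\tau$-periodic Hamiltonian
\[\Ham=K(P)+W(B,t)+\Err(B,P,t)\]
with the following properties. For $|t|\le\tau/2$,
\begin{gather}
\|W(\cdot,t)\|_{C^1}\le\frac{C\eps}{\eps^2+t^2},\label{Wbound}\\
\big|\eps\,W(B,t)-U_\ell(B,x_a(t/\eps))\big|\le C(\zeta+j^{-2})\,\rho(t/\eps).\label{Wlimit}
\end{gather}
The $C^2$ norm of $\Err$ with respect to $(B,P)$ is at most $C_R(\zeta+\delta)$, uniformly in $t$.
\end{prop}

\begin{proof}
Write $L=\sqrt a\,(1-z)$, and let
\[g(z)=\tfrac12\big((1-z)^{-2}-1\big),\qquad u(z,\sigma,B,t)=\widehat U\big(B,\,O(\sigma)\,x^\circ(\vartheta,\sqrt a(1-z),G(\sigma))\big).\]
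By Proposition \ref{keplerest}, for small $z$ and $\sigma$ the norm of $x^\circ$ in this formula is comparable to $|x_a(t/\eps)|$. Using also \eqref{Uhat}, we see that $u$ and each of its derivatives with respect to $(z,\sigma,B)$ are $O(\rho)$, where $\rho=\rho(t/\eps)\le8$.

Setting \eqref{reducedH} equal to $-1/(2a)$ gives
\begin{equation}\label{level}
g(z)=\kappa+\zeta\,u(z,\sigma,B,t),\qquad\text{with}\quad\kappa=\zeta\eps K(P),\quad\sigma=\delta\eps\,\mathbf m(B,P).
\end{equation}
Regard $\kappa$ and $\sigma$ as small independent variables. Since $g(0)=0$, $g'(0)=1$ and $\zeta$ is small, the equation has a unique small solution $z(\kappa,\sigma,B,t)$. Its derivatives with respect to $(\kappa,\sigma,B)$ are uniformly bounded. The inequality $g'-\zeta\partial_zu>0$ says that the derivative of \eqref{reducedH} with respect to $L$ is positive, so $t$ increases along the flow. We have
\[z=g^{-1}(\kappa)+\zeta\,\tilde u(\kappa,\sigma,B,t),\qquad \tilde u=u\int_0^1(g^{-1})'(\kappa+\xi\zeta u)\,d\xi ,\]
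where $u$ is evaluated at the solution. Thus $\tilde u$ and its derivatives with respect to $(\kappa,\sigma,B)$ are $O(\rho)$, and $\tilde u(0,0,B,t)=u(0,0,B,t)+O(\zeta\rho)$.

On the level, the symplectic potential is $\sqrt a\,d\vartheta+\delta\eps\,(\theta_N-\frac z{\zeta\eps}\,dt)$, where $\theta_N$ now refers to $(B,P)$. Its characteristics are the trajectories of
\[\Ham=\frac z{\zeta\eps}=\frac{g^{-1}(\zeta\eps K)}{\zeta\eps}+\frac1\eps\,\tilde u(\zeta\eps K,\delta\eps\,\mathbf m,B,t).\]
Define $W=\eps^{-1}\tilde u(0,0,B,t)$. Then \eqref{Wbound} follows from \eqref{decay}, and \eqref{Wlimit} from \eqref{Uhat}. In the $C^2$ norm on $\{|P|<R+2\}$, the first summand of $\Ham$ differs from $K$ by $O(\zeta\eps)$. By Taylor's formula, the second differs from $W$ by $O(\zeta+\delta)$.
\end{proof}

\section{Passage Through Pericenter}\label{sec:pass}

The limit of one revolution is described by the following functional, defined on the paths $\gamma:\R\to N$ with $\dot\gamma\in L^2$:
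\[
\A_\infty(\gamma)=\int_\R K(\dot\gamma)\,dt-
\begin{cases}
\displaystyle\int_\R U_2(\gamma(t),x_\infty(t))\,dt&\text{if }\ell=2,\\[3mm]
\displaystyle\int_\R U_\ell(\gamma(0),x_\infty(s))\,ds&\text{if }\ell\ge3 .
\end{cases}
\]
Let $w(B)=\inf\{\A_\infty(\gamma):\gamma(0)=B\}$. The potential terms are dominated by $C/(1+t^2)$. So, by the direct method, this infimum and the minimum of $w$ are attained. By \eqref{leading} the functional is a sum over the bodies, and therefore $w(B)=\sum_iw_i(B_i)$. We show that $w_1$ is never constant. In the two proofs we consider only the first body and omit its index.

\subsection{Quadrupole Case}

Here the torque is of order one, and no perturbative computation is available. We use symmetry and minimality instead.

\begin{prop}\label{quadrupole}
If $\ell=2$, then $w_1$ is not constant.
\end{prop}

\begin{proof}
Choose the body frame so that $\I=\diag(I_1,I_2,I_3)$ with $I_1\le I_2\le I_3$. By hypothesis $I_1<I_3$.

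Suppose that $w_1$ is constant. Then a minimizer with $\gamma(0)=B$ is also an unconstrained minimizer, so it is a smooth solution of the Euler--Lagrange equations. It is unique. Indeed, the past and the future of such a path are separately minimizing with the given value at $0$. The past of one minimizer followed by the future of another is therefore again a minimizer, hence smooth. So the two have the same velocity at $0$, and they coincide.

Let $S=\diag(-1,-1,1)$. The map $\gamma\mapsto S\gamma S$ preserves $\A_\infty$, because $Sx_\infty=-x_\infty$, $S$ commutes with $\I$ and \eqref{maccullagh} is even. By uniqueness, the minimizer with $\gamma(0)=\Id$ commutes with $S$ at all times. By continuity it consists of rotations about $\e_3$. The unit vector $u=\gamma^T\mathbf u(\nu)$ then lies in the plane of $\e_1$ and $\e_2$, so $u\cdot\I u\le I_2$. By \eqref{parabola}, $|x_\infty|^{-3}dt=(1+\cos\nu)\,d\nu$, which has total mass $2\pi$. Hence
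\begin{equation}\label{lower}
w_1(\Id)\ge\frac\pi{m_1}\,(\tr\I-3I_2).
\end{equation}
Equality requires that $\gamma$ be constant and that $u\cdot\I u=I_2$ for all $\nu$, which forces $I_1=I_2$.

Now take a constant path with the first principal axis normal to the orbit. For it
\[\int_{-\pi}^\pi(1+\cos\nu)\,u\cdot\I u\,d\nu=\pi(I_2+I_3),\]
and therefore
\begin{equation}\label{upper}
\min w_1\le\frac\pi{m_1}\Big(\tr\I-\frac32(I_2+I_3)\Big)\le\frac\pi{m_1}\,(\tr\I-3I_2).
\end{equation}
The last inequality is strict unless $I_2=I_3$. As $I_1<I_3$, at least one of \eqref{lower} and \eqref{upper} is strict. Thus $w_1(\Id)>\min w_1$, a contradiction.
\end{proof}

\subsection{Higher Multipole Case}

\begin{prop}\label{higher}
If $\ell\ge3$, then $w_1$ is not constant.
\end{prop}

\begin{proof}
The minimizers are the constant paths, and \eqref{parabola} gives
\[w_1(B)=-\Lambda(Y\circ B^T),\qquad\text{where}\quad\Lambda(Z)=\int_{-\pi}^\pi(1+\cos\nu)^{\ell-1}Z(\mathbf u(\nu))\,d\nu .\]
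The mean of $w_1$ over $SO(3)$ is zero, so if $w_1$ is constant then it vanishes. The spherical harmonics of degree $\ell$ form an irreducible representation, which is spanned by the rotations of $Y\ne0$. So $\Lambda$ would vanish on all of them.

Take $Z(u)=P_\ell(u\cdot\e_1)$, with $P_\ell$ the Legendre polynomial. We have
\[P_\ell(\cos\nu)=\sum_{n=0}^\ell c_n\cos\big((\ell-2n)\nu\big),\qquad c_n=4^{-\ell}\binom{2n}{n}\binom{2\ell-2n}{\ell-n}>0 .\]
The Fourier coefficients of $(1+\cos\nu)^{\ell-1}$ are positive at the frequencies of modulus at most $\ell-1$, and zero at the others. The frequency $\ell-2$ occurs in both functions. Hence $\Lambda(Z)>0$.
\end{proof}

We lift $w$ to the universal cover $\widetilde N$, which is $S^3$ or $S^3\times S^3$. By the two propositions we can fix $b\in S^3$ and $\Delta>0$, depending only on the bodies, with
\begin{equation}\label{barrier}
w(B)\ge\min w+4\Delta\qquad\text{whenever }B_1=b .
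\end{equation}

\section{Motions of Low Action}\label{sec:low}

Fix $k\ge2$. The remaining constants will be chosen in the order $R$, $t_0$, $\lambda_0$ and, once $\lambda_1$ is given, $j_0$.

Let $\chi(P)$ be a smooth function equal to $1$ for $|P|\le R$ and to $0$ for $|P|\ge R+1$. Put
\[\widetilde\Ham=K+W+\chi\Err,\qquad \eta=\sup_t\|\chi\Err(\cdot,\cdot,t)\|_{C^2}.\]
By Proposition \ref{attitude}, $\eta\to0$ as $j\to\infty$. We assume that $\eta\tau\le1$, that $\eta(R+2)\le1$, and that $\eta$ is so small that $\widetilde\Ham$ is uniformly convex in $P$. Its Legendre transform $\Lag$ is then smooth and uniformly convex. It equals $K-W$ for large velocities, and
\begin{equation}\label{Lbound}
|\Lag-(K-W)|\le\eta .
\end{equation}

For $n>k$ and $B',B''\in\widetilde N$, let $\Omega$ be the space of $H^1$ paths $\gamma:[\frac\tau2,\frac\tau2+n\tau]\to\widetilde N$ from $B'$ to $B''$. The pericenters occur at the times $\tau,2\tau,\dots,n\tau$. Let $\A=\int\Lag\,dt$ be the action and
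\[\Omega^-=\{\gamma\in\Omega:\A(\gamma)<\min\A+\Delta\}.\]
All the estimates below are uniform in $n$, $B'$ and $B''$.

\subsection{Low Action Paths. Characterization}

The paths of $\Omega^-$ are almost minimizing in the following sense.
\begin{itemize}
\item[$(*)$] On any subinterval, the action of $\gamma\in\Omega^-$ exceeds that of any other path with the same endpoints by less than $\Delta$.
\end{itemize}
By \eqref{Wbound}, the integral of $\|W(\cdot,t)\|_{C^1}$ over a period is at most $C$. Comparison with a minimal geodesic, together with \eqref{Lbound}, therefore gives
\begin{equation}\label{kinetic}
\int_IK(\dot\gamma)\,dt\le C\qquad\text{for }\gamma\in\Omega^-\text{ and every subinterval with }1\le|I|\le\tau .
\end{equation}

\begin{prop}\label{momentum}
The number $R$ can be chosen, depending only on the bodies, so that every critical point of $\A$ in $\Omega^-$ satisfies $|P|<R$ at all times. Such a critical point is therefore a motion of the two-body problem on $X_{\mu,h}$.
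\end{prop}

\begin{proof}
The velocity is $\partial_P\widetilde\Ham=\partial_PK+O(\eta)$. By \eqref{kinetic}, every interval of length $1$ contains a time at which $|P|\le C$. Along a trajectory $\dot K=\{K,W\}+\{K,\chi\Err\}$, and so
\[\Big|\frac d{dt}\sqrt{1+K}\Big|\le C\big(\|W(\cdot,t)\|_{C^1}+\eta(R+2)\big).\]
The integral of the right-hand side over an interval of length $1$ is at most $C$. Thus $|P|\le C$ at all times, with a constant that does not depend on $R$.
\end{proof}

The same differential inequality shows that the flow of $\widetilde\Ham$ is complete.

\begin{prop}\label{avoid}
If $\lambda_0$ is small and $j$ is large, every $\gamma\in\Omega^-$ satisfies $\gamma_1(i\tau)\ne b$ for $i=1,\dots,n$.
\end{prop}

\begin{proof}
By periodicity we may move the pericenter in question to $t=0$. Let $I=[-2t_0,2t_0]$, where $t_0\ge1$ and $4t_0\le\tau$. We extend paths on $I$ to $\R$ by constants. We claim that, for paths $c$ on $I$ with $\int_IK(\dot c)\,dt$ below a fixed bound,
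\begin{equation}\label{approx}
\Big|\int_I\Lag(c,\dot c,t)\,dt-\A_\infty(c)\Big|\le\frac C{t_0}+o(1).
\end{equation}
Here, for fixed $t_0$, the term $o(1)$ tends to zero uniformly in $c$ as $a,j\to\infty$ and $\zeta,\eta\to0$.

By \eqref{Lbound} it suffices to compare the potential terms. If $\ell=2$, then by \eqref{Wlimit} the function $W$ tends to $U_2(B,x_\infty(t))$ uniformly on $N\times I$. The part of $\A_\infty$ coming from $\R\setminus I$ is $O(1/t_0)$. If $\ell\ge3$, then $\eps\to0$, and \eqref{Wlimit} gives
\[\int_IW(c(t),t)\,dt=\int_{|s|\le2t_0/\eps}U_\ell(c(\eps s),x_a(s))\,ds+o(1).\]
The distance from $c(\eps s)$ to $c(0)$ is $O(\sqrt{\eps|s|})$. By \eqref{decay} and dominated convergence, the last integral differs from $\int_\R U_\ell(c(0),x_\infty(s))\,ds$ by $o(1)$. This proves \eqref{approx}.

Suppose now that $\gamma\in\Omega^-$ and $\gamma_1(0)=b$. By \eqref{kinetic}, \eqref{approx} and \eqref{barrier}, the action of $\gamma$ on $I$ is at least
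\[\min w+4\Delta-C/t_0-o(1).\]
Let $c_*$ be a fixed global minimizer of $\A_\infty$, lifted to $\widetilde N$. Define $c$ to be equal to $c_*$ on $[-t_0,t_0]$, and on the rest of $I$ join it to $\gamma(\pm2t_0)$ by minimal geodesics. These geodesics contribute $O(1/t_0)$ to the kinetic term. So $\int_IK(\dot c)\,dt\le C$ and $\A_\infty(c)\le\min w+C/t_0$. By \eqref{approx} and $(*)$,
\[3\Delta<C/t_0+o(1).\]
We choose $t_0$ so that $C/t_0\le\Delta$. We then take $\lambda_0$ so small and $j$ so large that the last term is at most $\Delta$, and we have a contradiction.
\end{proof}

\subsection{Low Action Paths. Topology}

Homology and cohomology are taken with coefficients in $\Z_2$.

\begin{prop}\label{betti}
If $\lambda_0$ is small, depending on $k$, and $j$ is large, then
\[\dim H_{2k}(\Omega^-)\ge\binom{n-1}k\qquad\text{for all }n>k\text{ and all }B',B''\in\widetilde N .\]
\end{prop}

\begin{proof}
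We construct cohomology classes first, and then cycles dual to them.

Let $\mathcal C$ be the space of paths $[0,\tau]\to S^3$ with both endpoints in $S^3\setminus\{b\}$. It fibers over the contractible space $(S^3\setminus\{b\})^2$, so the inclusion of each fiber is a homotopy equivalence. A fiber is homotopy equivalent to the based loop space of $S^3$. That space is simply connected and has $\pi_2=\pi_3(S^3)=\Z$. Hence $H^2(\mathcal C)=\Z_2$, and its generator $\alpha$ takes the value $1$ on a generator of $\pi_2$ of any fiber.

By Proposition \ref{avoid}, restriction of the first component to $[i\tau,(i+1)\tau]$ defines a continuous map $r_i:\Omega^-\to\mathcal C$ for $i=1,\dots,n-1$. Put $\alpha_i=r_i^*\alpha\in H^2(\Omega^-)$.

Fix a smooth family $(\beta_u)_{u\in S^2}$ of loops in the group $S^3$, based at the identity, which represents a generator of $\pi_2$ of the loop space. Let $\gamma$ be a minimizer of $\A$ in $\Omega$, and let $I_i=[i\tau+\frac\tau4,\,i\tau+\frac{3\tau}4]$. Given $u\in S^2$, we modify $\gamma$ on $I_i$ as follows. During the first half of $I_i$ the first component runs through the loop $\gamma_1(i\tau+\frac\tau4)\,\beta_u$, and the second component, if there is one, stays at rest. During the second half the path follows a minimal geodesic, chosen independently of $u$, to $\gamma(i\tau+\frac{3\tau}4)$.

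The new piece has speed $O(1/\tau)$, so its kinetic action is $O(1/\tau)$. By \eqref{Wbound}, also $\int_{I_i}\|W(\cdot,t)\|_{C^0}\,dt\le C/\tau$. By \eqref{Lbound}, the modification increases $\A$ by at most $C/\tau+\eta\tau$. We take $\lambda_0$ so small that $kC/\tau<\Delta/2$, and then $j$ so large that $k\eta\tau<\Delta/2$.

For a subset $T\subset\{1,\dots,n-1\}$ with $k$ elements, we perform this modification on each $I_i$ with $i\in T$, using independent parameters $u_i$. The result is a continuous map
\[f_T:(S^2)^T\longrightarrow\Omega^- .\]
If $i\notin T$, then $r_i\circ f_T$ is constant. If $i\in T$, then $r_i\circ f_T$ depends only on $u_i$ and takes values in one fiber of $\mathcal C$. It is obtained from $(\beta_u)$ by a translation and by concatenation with fixed paths, so it represents a generator of $\pi_2$ of that fiber. Hence $f_T^*\alpha_i$ is zero for $i\notin T$, and it is the generator coming from the $i$-th sphere for $i\in T$.

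It follows that, for any two subsets $T,T'$ with $k$ elements, the product $\prod_{i\in T'}\alpha_i$ takes the value $1$ on the cycle $f_T$ if $T'=T$, and the value $0$ otherwise. The $\binom{n-1}k$ cycles $f_T$ are therefore independent in $H_{2k}(\Omega^-)$.
\end{proof}

\subsection{Volume Growth}

We use the Morse inequalities in the following form. Let a smooth time-dependent Lagrangian on a closed manifold be uniformly convex in the velocities and of mechanical type for large velocities. Suppose that all critical points of the action with given endpoints are non-degenerate. Then the number of critical points of action less than $c$ is at least the sum of the Betti numbers of $\{\A<c\}$. See \cite{AS}.

\begin{proof}[Proof of Theorem \ref{growth}]
Choose the constants as in Propositions \ref{momentum}, \ref{avoid} and \ref{betti}, and write $X=X_{\mu,h}$. In this proof $C$ may also depend on $\mu$ and $h$, but not on $n$.

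Let $\Phi:T^*N\to T^*N$ be the map of $\widetilde\Ham$ from time $\tau/2$ to time $3\tau/2$. Let $\pi:T^*N\to N$ be the projection and
\[\Psi_n:T^*N\to N\times N,\qquad\Psi_n(z)=\big(\pi z,\ \pi\Phi^nz\big).\]
Let $\Sigma_n$ be the open set of those $z$ whose trajectory stays in $\{|P|<R\}$ during the first $n$ periods.

By Sard's theorem almost every point of $N\times N$ is a regular value of $\Psi_n$. Let $(B',B'')$ be a lift of a regular value. Then no non-zero Jacobi field along an extremal from $B'$ to $B''$ vanishes at both ends, so all critical points of $\A$ are non-degenerate. By the Morse inequalities and Proposition \ref{betti}, at least $\binom{n-1}k$ of them lie in $\Omega^-$. Their initial conditions are distinct, and by Proposition \ref{momentum} they belong to $\Sigma_n$. The area formula gives
\begin{equation}\label{area}
\int_{\Sigma_n}|\det D\Psi_n|\ \ge\ \operatorname{vol}(N)^2\binom{n-1}k .
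\end{equation}

By Proposition \ref{attitude}, the set $\Sigma=\{|P|\le R,\ t=\tau/2\}$ is a compact hypersurface of $X$, with boundary, transverse to the flow $\varphi$. For $z\in\Sigma_n$ we have $\Phi^nz=\varphi_{s(z)}z$ with $0<s(z)\le Cn$. The derivative $D\Phi^n(z)$ is the restriction of $D\varphi_{s(z)}(z)$, followed by the projection onto $T\Sigma$ along the flow.

Let $J_s(z)$ be the largest of the norms of the exterior powers of $D\varphi_s(z)$, including the zeroth. It is comparable to the density of the volume of the graph of $\varphi_s$. It changes at most by a bounded factor when $\varphi_s$ is composed, on either side, with the flow for a bounded time. Take $s_0>0$ so small that $(z,s)\mapsto\varphi_sz$ embeds $\Sigma\times[0,s_0]$ in $X$. For $z\in\Sigma_n$ and $s\in[0,s_0]$ we then have
\[|\det D\Psi_n(z)|\le C\,J_{s(z)}(z)\le C\sum_{0\le i\le Cn}J_i(\varphi_sz),\]
where $i$ runs over the integers. Integrating over $\Sigma_n\times[0,s_0]$ and using \eqref{area}, we find
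\[\binom{n-1}k\le C\sum_{0\le i\le Cn}\Vol(i)\qquad\text{for all }n>k .\]
If $\gr(X)<k-1$, the right-hand side would be $o(n^k)$, which is impossible.
\end{proof}

\subsection{Classification of the Integrable Cases}

\begin{proof}[Proof of Theorem \ref{main}]
(a) If both bodies are centrobaric, then $U=0$ and the inertia tensors are scalar. The system is the product of the Kepler problem with free spherical tops. The functions
\[H,\qquad|\vr\times\vp|^2,\qquad|\Pi_i|^2,\qquad\Pi_i\cdot\e_3,\]
together with $|B_1\Pi_1+B_2\Pi_2|^2$ when there are two extended bodies, are analytic, invariant under rotations and in involution. There are $4$ or $7$ of them. They are independent on a dense subset of $\mathcal P_\mu$, as one sees in the variables of Andoyer and Deprit.

(b) Apply Theorem \ref{growth} with $k=15$ and $\lambda_1=\lambda_0/2$. For every large $j$ it gives an interval of energies with $\gr(X_{\mu,h})\ge14$. By Proposition \ref{levels} these levels are compact analytic manifolds of dimension $7$ or $13$. By Proposition \ref{polynomial} none of them is integrable.

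Finally, suppose that $H,F_2,\dots,F_n$ were a Liouville family on $\{H<0\}$. The set where these functions are dependent is analytic and nowhere dense, so it has measure zero. By Fubini's theorem it meets almost every level of the interval in a null set. On such a level, the Hamiltonian vector fields of $H,F_2,\dots,F_n$ and the map $F=(F_2,\dots,F_n)$ satisfy Definition \ref{integrable}. This is a contradiction.
\end{proof}

\begin{rem}
The theorem concerns complete families of real-analytic integrals. It does not list the bodies that admit a single additional integral, and it does not exclude integrals that are only $C^\infty$. Nor do we prove that the topological entropy is positive. Proposition \ref{momentum} needs the excess of action to be bounded independently of $n$, and this limits the number $k$ of extra turns on a given level.
\end{rem}

\appendix
\section{Volume Growth of Integrable Flows}

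\paragraph{Definable sets.}
A set or a map is \emph{definable} if it is definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal \cite{DMM}. Globally subanalytic sets are definable. So are, in particular, compact analytic submanifolds of a Euclidean space and analytic maps between them. We use the following facts. For (D1) and (D2) see \cite{vdD}.
\begin{itemize}
\item[(D1)] A countable definable set is finite. In a definable family of sets, the finite members have bounded cardinality.
\item[(D2)] (Hardt triviality.) If $F:Z\to\R^m$ is continuous and globally subanalytic, then $\R^m$ is a finite union of globally subanalytic sets $D$, over each of which $F$ is equivalent to a projection $D\times Z_D\to D$ by a globally subanalytic homeomorphism.
\item[(D3)] If $f(z,s)$ is globally subanalytic and is integrable in $s\in[0,1]$ for each $z$, then $\int_0^1f(z,s)\,ds$ is a polynomial in globally subanalytic functions of $z$ and logarithms of such functions \cite{CLR,CM}. It is therefore definable.
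\item[(D4)] In a definable family of subsets of a ball, the members of dimension at most $d$ have uniformly bounded $d$-dimensional volume. This follows from (D1) and the area formula, applied to the projections onto the coordinate $d$-planes.
\end{itemize}

\paragraph{The polynomial bound.}
Angle variables may degenerate at the singular fibers of an integrable system. The proof below shows that they can nevertheless be chosen definable, and this is enough to control volumes.

\begin{prop}\label{polynomial}
Let $\varphi_t$ be the flow of an integrable vector field on a compact analytic manifold $X$ of dimension $d$, and let $p$ be as in Definition \ref{integrable}. Then $\Vol(t)=O(t^p)$ as $t\to\infty$. In particular $\gr(X)\le d$.
\end{prop}

\begin{proof}
Embed $X$ analytically in a Euclidean space. The fields $v_1,\dots,v_p$ generate an analytic action $(\xi,z)\mapsto\xi\cdot z$ of $\R^p$ on $X$, with $\varphi_tz=(t\e_1)\cdot z$. Let $X_0$ be the set where the $v_i$ are independent and $F$ is a submersion. It is open, invariant and subanalytic, and its complement has measure zero. The orbits in $X_0$ are open in the fibers of $F|_{X_0}$, so they are the connected components of these fibers. The stabilizer $\Gamma_z$ of a point $z\in X_0$ is a discrete subgroup of $\R^p$, and it is constant along the orbit.

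\emph{Definable angles.} Apply (D2) to $F|_{X_0}$ and decompose each $Z_D$ into cells. Each cell is subanalytically homeomorphic to an open cube. Join every point of a cell to its center by the image of a segment, and join the center by a fixed subanalytic path to a base point of its connected component. In this way we obtain a base point $o(z)$ in the orbit of $z$, depending only on that orbit, and a continuous path $c_z:[0,1]\to\R^p\cdot z$ from $o(z)$ to $z$. Both $o(z)$ and $c_z(s)$ are globally subanalytic functions of their arguments.

The path $c_z$ is piecewise $C^1$ with piecewise monotone coordinates, so it is absolutely continuous. Its image is a compact subset of the orbit. Write $\dot c_z(s)=\sum_if_i(z,s)\,v_i(c_z(s))$, and put $f_i=0$ at the finitely many $s$ where the derivative does not exist. The $f_i$ are globally subanalytic and integrable in $s$. By (D3) the map
\[A:X_0\to\R^p,\qquad A(z)=\int_0^1\big(f_1(z,s),\dots,f_p(z,s)\big)\,ds\]
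is definable. By construction $z=A(z)\cdot o(z)$.

\emph{Finitely many periods.} For $z\in X_0$ and $s\in[0,1]$, the vector
\[A(z)+s\,\e_1-A(\varphi_sz)\]
belongs to $\Gamma_z$ and depends definably on $(z,s)$. When $z$ runs over the orbit with base point $o$, its values form a countable definable set. By (D1) this set is finite, with at most $q$ elements for some $q$ independent of $o$. Listing them in lexicographic order, with repetitions if necessary, we obtain definable functions $\varpi_1(o),\dots,\varpi_q(o)\in\Gamma_o$. If we divide $[0,t]$ into $\lceil t\rceil$ equal steps, we get
\begin{equation}\label{periods}
A(\varphi_tz)=A(z)+t\,\e_1-\sum_{i=1}^qn_i\,\varpi_i(o(z))
\end{equation}
for some integers $n_i\ge0$ with $\sum n_i=\lceil t\rceil$.

\emph{Finitely many relations.} Let $\mathcal N(o)\subset\R^q$ be the kernel of the linear map $\mathbf n\mapsto\sum n_i\varpi_i(o)$. Its codimension is at most $p$. It is a rational subspace, because a $\Z$-basis of the discrete group $\Gamma_o$ is linearly independent over $\R$. The definable map $o\mapsto\mathcal N(o)$ thus has countable image, and by (D1) it takes finitely many values.

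For each value $\mathcal N$, the image of $\Z^q$ in $\R^q/\mathcal N$ is a lattice of rank at most $p$. So the vectors $\mathbf n\in\Z^q$ with $|\mathbf n|\le\lceil t\rceil$ fall into $O(t^p)$ classes modulo $\mathcal N$. Hence there is a set $S_t\subset\Z^q$ with $O(t^p)$ elements such that, for every $z\in X_0$, equation \eqref{periods} holds with some $\mathbf n\in S_t$.

\emph{Conclusion.} The sets
\[Z(t,\mathbf n)=\Big\{(z,z')\in X_0\times X_0:\ o(z')=o(z),\ \ A(z')=A(z)+t\,\e_1-\sum_in_i\,\varpi_i(o(z))\Big\}\]
form a definable family with parameters $(t,\mathbf n)\in\R\times\R^q$. If $\mathbf n\in\Z^q$ and $(z,z')\in Z(t,\mathbf n)$, then $z'=A(z')\cdot o(z)=\varphi_tz$. So these members have dimension at most $d$, and by (D4) their volumes are bounded independently of $t$ and $\mathbf n$. The graph of $\varphi_t$ over $X_0$ is the union of the sets $Z(t,\mathbf n)$ with $\mathbf n\in S_t$. The rest of the graph has zero volume. Therefore $\Vol(t)=O(t^p)$.
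\end{proof}

\end{document}
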